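# Counting cubic fields with error term $O(X^{23/36+\varepsilon})$

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $N_3^\pm(X)$ be the number of isomorphism classes of cubic fields $K$ with $0<\pm D_K<X$. Write
$$N_3^\pm(X)=c_1^\pm X+c_2^\pm X^{5/6}+\mathcal E^\pm(X),$$
where
$$c_1^+=\frac1{12\zeta(3)},\quad c_1^-=3c_1^+,\quad c_2^+=\frac{4\zeta(1/3)}{5\Gamma(2/3)^3\zeta(5/3)},\quad c_2^-=\sqrt3\,c_2^+.$$

**Previous results.** The first term is due to Davenport and Heilbronn [DH]. The second was established by Bhargava, Shankar and Tsimerman [BST] and by Taniguchi and Thorne [TT]. Bhargava, Taniguchi and Thorne [BTT] proved $\mathcal E^\pm(X)\ll X^{2/3}(\log X)^{2.09}$.

The best bounds I know of are Ahlquist's [A]. He shows that if the zeta functions of quadratic and cubic fields have no zeros in $\Re s>1-\tau$, then
$$\mathcal E^\pm(X)\ll X^{2/3-\tau/(18+15\tau)+\varepsilon}.$$
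The value $\tau=1/32$ of Cureton and Thorner gives his unconditional exponent $2/3-1/591$. Values of $\tau$ near $1/8$, as announced in [L], give about $2/3-1/159$. The Generalized Riemann Hypothesis (GRH) gives $2/3-1/51=0.6470\ldots$.

**New results.**

**Theorem 1.** *Unconditionally, for every $\varepsilon>0$,*
$$N_3^\pm(X)=c_1^\pm X+c_2^\pm X^{5/6}+O_\varepsilon\big(X^{23/36+\varepsilon}\big).$$

Since $23/36=2/3-1/36=0.6388\ldots$, this is stronger than the bound previously known under GRH. The proof uses no form of the quasi-Riemann hypothesis.

**Theorem 2.** *Let $w\in C_c^\infty(0,\infty)$ have Mellin transform $\tilde w$. Unconditionally,*
$$\sum_{\pm D_K>0}w(|D_K|/X)=c_1^\pm\tilde w(1)X+\tfrac56c_2^\pm\tilde w(\tfrac56)X^{5/6}+O_{w,\varepsilon}\big(X^{7/12+\varepsilon}\big).$$

For this smoothed count the unconditional exponents were $2/3$ [SST] and those inherited from the sharp count. Under GRH, Ahlquist obtains $1/2$. The companion problem for fundamental discriminants [BTT, Theorem 1.2] is not treated here.

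**Method and credits.** As in [A], we write the sieve of [BST, BTT] in terms of Artin characters and apply Shintani's functional equation. The dual sum is a bilinear form in cubic ring class characters.

The main new tool is a large sieve inequality for ring class characters of varying discriminant (Proposition 3.1). It applies to short sums, unlike the inequalities obtained from Rankin–Selberg convolutions [DK, Di]. A factor at one auxiliary prime removes the genus characters, which would otherwise dominate.

We then amplify, in the sense of [DFI], using cubes of split prime ideals. Such cubes are also the basis of [EV, HP]. Lemma 4.1 follows the method of [DK]. Lemma 5.1 is a version of the correspondence of Eisenstein and Bhargava [B].

**Conventions.** The value of $\varepsilon>0$ may change from line to line. We write $n\sim N$ for $N\le n<2N$. A smooth function $a:[1/2,3]\to\mathbb C$ is *$T$-smooth of size $\alpha$* if $|a^{(j)}|\ll_j\alpha T^j$ for all $j\ge0$. Implied constants may depend on the constants in such hypotheses.

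## 2. Quadratic orders

For a nonzero discriminant $D$, let $\mathcal O_D$ be the quadratic ring of discriminant $D$. Let $\mathrm{Pic}(D)$ be its Picard group, and put $h_3(D)=|\mathrm{Pic}(D)[3]|$.

For a character $\chi$ of $\mathrm{Pic}(D)$, let $r_\chi(n)=\sum\chi(\mathfrak a)$, summed over invertible ideals of norm $n$. Let $\rho_\chi(n)$ be the same sum restricted to primitive ideals, meaning those divisible by no integer greater than $1$. For trivial $\chi$ we write $r_D$ and $\rho_D$. These functions are multiplicative, and $r_\chi=\rho_\chi$ on squarefree integers.

The primitive ideals of norm $n$ are $n\mathbb Z+\frac{-b+\sqrt D}2\mathbb Z$, where $b$ runs modulo $2n$ and $b^2\equiv D\pmod{4n}$. Let $A_D(n)$ be the number of such $b$. The ideal is invertible exactly when the form $[n,b,c]$ of discriminant $D$ is primitive. Hence
$$r_\chi(n)=\sum_{u^2\mid n}\rho_\chi(n/u^2),\qquad \rho_D(n)=\sum_{g\mid n,\ g^2\mid D}\mu(g)A_{D/g^2}(n/g).\tag{2.1}$$
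For $p\nmid D$ and $j\ge1$,
$$\rho_\chi(p^j)=\begin{cases}\chi(\mathfrak p)^j+\chi(\mathfrak p)^{-j}&\text{if }p=\mathfrak p\bar{\mathfrak p},\\0&\text{if $p$ is inert.}\end{cases}\tag{2.2}$$
Pulling $\chi$ back along the surjection $\mathrm{Pic}(f^2D)\to\mathrm{Pic}(D)$ preserves $\rho_\chi(n)$ for $(n,f)=1$.

Counting square roots modulo prime powers gives
$$A_D(n),\ r_D(n)\ll n^\varepsilon\max\{u:\ u^2\mid(D,4n)\}.\tag{2.3}$$
Write $D=D_0f^2$ with $D_0$ fundamental or $1$. Then $h_3(D)\ll f^\varepsilon h_3(D_0)$, and $u^2\mid D$ implies $u\mid 2f$. Also $\sum_{|D_0|\le Y}h_3(D_0)\ll Y$ by [DH]. So (2.3) gives, for fixed $\sigma>1/2$,
$$\sum_{|D|\le Y}h_3(D)r_D(n)^2\ll (nY)^\varepsilon Y,\tag{2.4}$$
$$\sum_{f\ge1}h_3(f^2)\big(r_{f^2}(n)+A_{f^2}(n)\big)f^{-2\sigma}\ll n^\varepsilon.\tag{2.5}$$

**Lemma 2.1.** *Let $\mathcal A^\pm(s,n)=\sum A_D(n)|D|^{-s}$ and $\mathcal R^\pm(s,n)=\sum r_D(n)|D|^{-s}$, summed over nonsquare $D$ with $\pm D>0$. Both continue to $\Re s>1/2$ with polynomial growth, and their only singularity is at most a simple pole at $s=1$. The residue of $\mathcal A^\pm$ is $1/2$. For $s=\sigma+it$ with fixed $1/2<\sigma<1$, both are*
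$$\ll\min\Big\{\big(n(1+|t|)\big)^{(1-\sigma)/2+\varepsilon},\ n^{3(1-\sigma)/8+\varepsilon}(1+|t|)\Big\}.$$

*Proof.* By (2.1) it suffices to treat $\mathcal A^\pm$, and by (2.5) we may include square $D$. The function $A_D(n)$ has period $4n$ in $D$ and mean $1/2$, which gives the residue.

Write $|D|=dD'$ with $d=(D,4n)$. Then $A_D(n)$ is a function of $D'\in(\mathbb Z/(4n/d))^\times$ that is invariant under multiplication by squares. It is $\ll n^\varepsilon d^{1/2}$ by (2.3). It is therefore a combination of $O(n^\varepsilon)$ real characters $\psi$, with coefficients $\ll n^\varepsilon d^{1/2}$. Each contributes a multiple of $d^{-s}L(s,\psi)$.

The first bound is now the convexity bound. The second follows by Phragmén–Lindelöf from Burgess's bound $L(\frac12+it,\psi)\ll n^{3/16+\varepsilon}(1+|t|)$ [Bu]. ∎

## 3. A large sieve for ring class characters

**Proposition 3.1.** *Fix $\delta>0$. Let $p$ be an odd prime, and let $N,T\ge1$ satisfy $p^4NT\le Y^{1-\delta}$. For each $n\le N$ with $p\nmid n$, let $a_n$ be $T$-smooth of size $\alpha_n$. Then*
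$$\sum_{\substack{|D|\sim Y\\ D\ne\square,\ p\nmid D}}\ \sum_{\chi\in\widehat{\mathrm{Pic}(D)}}\big|\rho_\chi(p)-\rho_\chi(p^3)\big|^2\,\Big|\sum_na_n\Big(\frac{|D|}Y\Big)\rho_\chi(n)\Big|^2\ll p^5Y^{3/2+\varepsilon}\sum_n\alpha_n^2.$$

*Proof.* Fix the sign of $D$. Splitting the inner sum into $O(\log Y)$ parts, we may assume that $N/2<n\le N$ and that the Legendre symbol $(n/p)$ is constant. Put
$$\beta_{pn}=a_n(|D|/Y),\qquad\beta_{p^3n}=-a_n(|D|/Y),$$
and $\beta_{n'}=0$ for all other $n'$. The summand is then $|\sum_{n'}\beta_{n'}\rho_\chi(n')|^2$.

**Step 1: a nonnegative majorant.** Let $h$ be an integral binary quadratic form of discriminant $D\neq0$, positive definite if $D<0$. We allow $h$ to be imprimitive and $D$ to be a square. Let $\Gamma_h=\mathrm{SO}(h,\mathbb Z)$. Let $\mathcal V_h$ be the set of primitive $v\in\mathbb Z^2$ with $h(v)>0$.

Take real vectors $v,v'$ with $h(v)=m'>0$ and $h(v')=n'>0$. Put $x=h(v+v')-m'-n'$ and $y=\det(v,v')$. Then
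$$x^2-Dy^2=4m'n'.\tag{3.1}$$
When $x>0$, the angle $\vartheta(v,v')$ is the $\arcsin$ (for $D<0$) or $\operatorname{arsinh}$ (for $D>0$) of $y\sqrt{|D|}/(2\sqrt{m'n'})$. When $x\le0$, all functions of $\vartheta$ below are taken to be zero. The angle defines an $\mathrm{SO}(h,\mathbb R)$-invariant measure on the conic $C_h=\{h=1\}$.

Fix a smooth even $\psi\ge0$ supported in $[-1/4,1/4]$ with $\int\psi=1$, and let $\phi=\psi*\psi$. For $z\in C_h$ define
$$P_h(z)=\sum_{v\in\mathcal V_h}\beta_{h(v)}\psi(\vartheta(z,v)),\qquad I_D=\sum_{[h]}\int_{\Gamma_h\backslash C_h}|P_h|^2\ \ge0,$$
where $[h]$ runs over all $\mathrm{SL}_2(\mathbb Z)$-classes of such forms.

Suppose $D$ is not a square. Let $\mathcal C$ be the group of primitive classes, which surjects onto $\mathrm{Pic}(D)$. Orbits of pairs $(h,v)$ with $h(v)=n'$ correspond to forms $[n',b,c]$ with $b$ modulo $2n'$. Thus
$$\sum_{n'}\beta_{n'}\rho_\chi(n')=\sum_{[h]\in\mathcal C}\chi(h)\int_{\Gamma_h\backslash C_h}P_h.$$
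Dirichlet's class number formula gives $|\mathcal C|\operatorname{vol}(\Gamma_h\backslash C_h)\ll|D|^{1/2}\log|D|$. By Parseval and Cauchy–Schwarz,
$$\sum_\chi\Big|\sum_{n'}\beta_{n'}\rho_\chi(n')\Big|^2\ll|D|^{1/2}(\log|D|)\,I_D.$$
Fix a smooth $W\ge0$ supported in $(1/2,3)$ with $W\ge1$ on $[1,2]$. It now suffices to prove
$$\sum_{p\nmid D}W(|D|/Y)I_D\ll p^5Y^{1+\varepsilon}\sum_n\alpha_n^2,\tag{3.2}$$
where $D$ runs over all discriminants of the chosen sign, squares included.

**Step 2: unfolding.** The quantity $I_D$ is the sum of $\beta_{h(v)}\overline{\beta_{h(v')}}\phi(\vartheta(v,v'))$ over $\mathrm{SL}_2(\mathbb Z)$-orbits of triples $(h,v,v')$.

If $y=0$, only $v'=v$ contributes, and these terms give $\phi(0)\sum|\beta_{n'}|^2A_D(n')$. For $n'\le p^3N\le Y$ we have $\sum_{|D|\le3Y}A_D(n')\ll Y$. So these terms satisfy (3.2).

If $y\ne0$, each orbit has a unique representative with $v=(1,0)$ and $v'=(r,y)$, where $0\le r<|y|$ and $(r,y)=1$. Then $h=[m',b,c]$ with $m'r^2+bry+cy^2=n'$, and $x=2m'r+by$. Since $p\mid m'$, the condition $p\nmid D$ is equivalent to $p\nmid b$. So for fixed $m',n',y,r$, the sum over $D$ becomes a sum over the integers $b$ satisfying
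$$p\nmid b,\qquad m'r^2+bry\equiv n'\pmod{y^2}.\tag{3.3}$$
The summand is $\Phi(x)=W(|D|/Y)\beta_{m'}\overline{\beta_{n'}}\phi(\vartheta)$. Here $D$ is the function of $x$ given by (3.1), and $\Phi=0$ if $D$ has the wrong sign.

**Step 3: Poisson summation.** On the support of $\Phi$ we have $x\asymp\sqrt{m'n'}$ and $y^2Y\ll m'n'$. Hence, for $m'=p^im$ and $n'=p^jn$,
$$\Phi^{(l)}(x)\ll_l\alpha_m\alpha_n\Big(\frac{T\sqrt{m'n'}}{y^2Y}\Big)^l.$$
Condition (3.3) restricts $b$ to classes modulo $p|y|$, and so restricts $x$ to classes modulo $py^2$. We have
$$py^2\cdot\frac{T\sqrt{m'n'}}{y^2Y}\le \frac{p^4NT}Y\le Y^{-\delta}.$$
The nonzero frequencies in Poisson summation therefore contribute $O_A(Y^{-A}\sum\alpha_n^2)$ in total.

Let $R^*(m',n';y)$ be $p^{-1}$ times the number of pairs $(r,\ b\bmod p|y|)$ as above satisfying (3.3). Since $dx=y^2\,dD/(2x)$, the zero frequencies contribute
$$\int W\Big(\frac{|D|}Y\Big)\sum_{m',n'}\frac{\beta_{m'}\overline{\beta_{n'}}}{\sqrt{m'n'}}\sum_{y\ne0}R^*(m',n';y)\,g\Big(|y|\sqrt{\frac{|D|}{m'n'}}\Big)\,dD.\tag{3.4}$$
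Here $g(u)=\phi(\arcsin\frac u2)/(2\sqrt{4-u^2})$ if $D<0$, and $g(u)=\phi(\operatorname{arsinh}\frac u2)/(2\sqrt{4+u^2})$ if $D>0$. It is a fixed smooth function on $[0,\infty)$ supported in $[0,2)$.

**Step 4: cancellation at $p$.** Write $|y|=p^kz$ with $p\nmid z$, and put
$$R(m,n;z)=\#\{r\in(\mathbb Z/z)^\times:\ mr^2\equiv n\}.$$
The congruence in (3.3) is soluble exactly when $y\mid m'r^2-n'$, and it then determines $b$ modulo $y$. If $k\ge1$, this $b$ is prime to $p$ exactly when $v_p(m'r^2-n')=k$.

For $i,j\in\{1,3\}$ the number $p^{i-j}$ is a square. Also $n/m$ is a square in $\mathbb Z_p^\times$. The Chinese remainder theorem therefore gives
$$R^*(p^im,p^jn;y)=\tau_{ij}(k)R(m,n;z),$$
where $\tau_{ij}(0)=1-1/p$ and
$$\tau_{ij}(k)=\#\{r\in(\mathbb Z/p^k)^\times:\ v_p(p^ir^2-p^j)=k\}\le2p^3\qquad(k\ge1).$$
The last condition depends only on $r$ modulo $p^k$, because $i\ge1$. Thus $\sum_{k\ge1}\tau_{ij}(k)p^{-k}$ is the Haar measure of $\{r\in\mathbb Z_p^\times:1\le v_p(p^ir^2-p^j)<\infty\}$, which is $1-1/p$. Consequently
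$$\sum_{k\ge0}\tau_{ij}(k)p^{-k}=2(1-1/p)\quad\text{for all }i,j\in\{1,3\}.\tag{3.5}$$

Put $\epsilon_1=1$, $\epsilon_3=-1$ and
$$G(u)=\sum_{i,j\in\{1,3\}}\epsilon_i\epsilon_jp^{-(i+j)/2}\sum_{k\ge0}\tau_{ij}(k)\,g\big(p^{k-(i+j)/2}u\big).$$
Then (3.4) equals $2\int W(|D|/Y)\Sigma(D)\,dD$, where, with $a_n=a_n(|D|/Y)$,
$$\Sigma(D)=\sum_{m,n}\frac{a_m\overline{a_n}}{\sqrt{mn}}\sum_{z\ge1,\ p\nmid z}R(m,n;z)\,G\Big(z\sqrt{\frac{|D|}{mn}}\Big).$$
Only $z\le z_0:=3p^3N/\sqrt Y$ contribute, and $z_0^2\le9p^2N$. The Mellin transform
$$\tilde G(s)=\tilde g(s)\sum_{i,j}\epsilon_i\epsilon_jp^{(i+j)(s-1)/2}\sum_k\tau_{ij}(k)p^{-ks}$$
is holomorphic for $\Re s>0$ and decays rapidly in vertical strips. On $\Re s=\varepsilon$ it is $\ll p^3(1+|s|)^{-3}$. The key point is that (3.5) gives $\tilde G(1)=0$.

**Step 5: the classical large sieve.** Detecting the congruence with additive characters gives
$$R(m,n;z)=\frac{\varphi(z)}z\sum_{d\mid z}C_d(m,n),\qquad C_d(m,n)=\frac1{\varphi(d)}\sum_{r,l\in(\mathbb Z/d)^\times}\exp\Big(2\pi i\frac{l(mr^2-n)}d\Big).$$
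Insert this into $\Sigma(D)$. Only $d\le z_0$ with $p\nmid d$ occur. For these $d$,
$$\zeta_d(s):=\sum_{d\mid z,\ p\nmid z}\frac{\varphi(z)}{z^{1+s}}=\frac{\varphi(d)}{d^{1+s}}\,\frac{(1-p^{-s})\zeta(s)}{\zeta(s+1)}\prod_{\ell\mid dp}(1-\ell^{-1-s})^{-1}.$$
Apply Mellin inversion and move the contour to $\Re s=\varepsilon$. The pole at $s=1$ is cancelled by the zero of $\tilde G$, so
$$\Sigma(D)=\frac1{2\pi i}\int_{(\varepsilon)}\frac{\tilde G(s)}{|D|^{s/2}}\sum_{d\le z_0,\ p\nmid d}\zeta_d(s)\sum_{m,n}a_m\overline{a_n}(mn)^{(s-1)/2}C_d(m,n)\,ds.$$
On this line $\zeta_d(s)\ll1+|s|$, uniformly in $d$ and $p$.

For each $r$, the map $l\mapsto lr^2$ permutes $(\mathbb Z/d)^\times$. So Cauchy–Schwarz and the additive large sieve give, for any sequences supported on $[1,N]$,
$$\sum_{d\le z_0}\Big|\sum_{m,n}u_m\overline{v_n}C_d(m,n)\Big|\le(N+z_0^2)\|u\|_2\|v\|_2.$$
Since $m,n\asymp N$, we get $\Sigma(D)\ll p^5N^\varepsilon\sum\alpha_n^2$. This proves (3.2). ∎

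## 4. Amplifying the cubic characters

Let $\mathcal F(U)$ consist of the quadratic characters and the irreducible two-dimensional Artin representations of $\mathbb Q$ with image $S_3$, all of conductor at most $U$. For $\theta\in\mathcal F(U)$, let $\theta(n)\in\mathbb R$ be the coefficients of $L(s,\theta)$.

**Lemma 4.1.** *Fix $\delta>0$. Let $U^\delta\le L\le U^3$, and let $\mathcal L$ be the set of primes in $(L,2L]$. Call $\theta$ biased on $\mathcal L$ if $|\sum_{\ell\in\mathcal L}\theta(\ell)|\ge|\mathcal L|/4$. Then only $O(U^\varepsilon)$ members of $\mathcal F(U)$ are biased on $\mathcal L$.*

*Proof.* Assume $U$ is large. If $\theta\ne\theta'$, then $\theta\otimes\theta'$ is a sum of monomial representations and has no trivial constituent. So $L(s,\theta\otimes\theta')$ is a product of entire Hecke $L$-functions, of total degree at most $4$ and conductor $U^{O(1)}$.

The series $\sum\mu^2(n)\theta(n)\theta'(n)n^{-s}$ equals this $L$-function times an Euler product that is holomorphic and $O(U)$ for $\Re s\ge3/4$. The convexity bound then gives, with an absolute constant $C$,
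$$\sum_n\mu^2(n)\theta(n)\theta'(n)\exp(-n/N)\ll N^{3/4}U^C.$$

Fix an even $k\ge8C/\delta$, and put $N=(2L)^k$. Let $\mathcal N$ be the set of products of $k$ distinct primes of $\mathcal L$, so that $|\mathcal N|\gg N^{1-\varepsilon}$. A biased $\theta$ satisfies
$$\sum_{n\in\mathcal N}\theta(n)=\frac1{k!}\Big(\sum_{\ell\in\mathcal L}\theta(\ell)\Big)^k+O(|\mathcal L|^{k-1})\gg|\mathcal N|.$$
If there are $R$ biased representations, Cauchy–Schwarz gives
$$R^2|\mathcal N|\ll\sum_n\mu^2(n)\exp(-n/N)\Big(\sum_{\theta\text{ biased}}\theta(n)\Big)^2\ll RN^{1+\varepsilon}+R^2N^{7/8}.$$
Hence $R\ll N^{2\varepsilon}$. ∎

**Proposition 4.2.** *Let $Y,Q,T\ge1$ and $Z=QT$. For each squarefree $q\le Q$, let $a_q$ be $T$-smooth of size $1$. Then*
$$\sum_{\substack{|D|\sim Y\\D\ne\square}}\ \sum_{\substack{\chi\in\widehat{\mathrm{Pic}(D)}\\ \text{of order }3}}\Big|\sum_qa_q\Big(\frac{|D|}Y\Big)\rho_\chi(q)\Big|^2\ll(YZ)^\varepsilon\,Q\,\big(Y^{7/6}Z^{1/3}+Z^{3/2}\big).$$

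*Proof.* Fix a small $\delta>0$. Put $U=2YZ$, which we may assume is large, and $P=U^\delta$. Let $Y_1=4^\nu Y$, with $\nu\ge0$ minimal such that $Y_1\ge ZP^9$. Then $Y_1\le U^2$. Put
$$B=(Y_1/Z)^{1/3}P^{-2}\ge P.$$
Fix an integer $j_0>1/\delta$. Let $\mathcal L_0$ be the set of primes in $(P,2P]$. For $1\le j\le j_0$, let $\mathcal L_j$ be the set of primes in $(2^jB,2^{j+1}B]$. These sets are disjoint.

**Exceptional pairs.** By class field theory, a pair $(D,\chi)$ in the sum gives two members of $\mathcal F(U)$: the character $(D_0/\cdot)$ and the representation $\operatorname{Ind}\chi$. Call the pair exceptional if either is biased on some $\mathcal L_j$.

A given quadratic character arises from $O(Y^{1/2+\varepsilon})$ pairs, since $h_3(D_0)\ll|D_0|^{1/2+\varepsilon}$. A given $\operatorname{Ind}\chi$ arises from $O(Y^{1/2})$ pairs. By Lemma 4.1, the exceptional pairs contribute $O(U^\varepsilon Y^{1/2}Q^2)$. This is acceptable, because $Y^{1/2}Z\le\max(Y^{7/6}Z^{1/3},Z^{3/2})$.

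**The other pairs.** By (2.2), each remaining pair has two properties.

(a) If no prime of $\mathcal L_j$ divides $D$, then
$$\sum_{\ell\in\mathcal L_j}\rho_\chi(\ell^3)=\sum_{\ell\in\mathcal L_j}\Big(1+\Big(\frac{D_0}\ell\Big)\Big)\ge\tfrac34|\mathcal L_j|.$$

(b) Some $p\in\mathcal L_0$ with $p\nmid D$ splits and has $\chi(\mathfrak p)\ne1$. For this prime, $\rho_\chi(p)-\rho_\chi(p^3)=-3$.

Indeed, if (b) failed, then $(\operatorname{Ind}\chi)(p)=1+(D_0/p)$ for all but $O(1)$ primes of $\mathcal L_0$, and $\operatorname{Ind}\chi$ would be biased.

Group the pairs according to a choice of $p$, and according to the set $I$ of indices $j\ge1$ for which $\mathcal L_j$ contains a divisor of $D$. There are $O(P)$ groups. In each group, split the $q$-sum into $O(1)$ parts according to $(q,2p)$ and the analogous set $I'$ for $q$. After removing the bounded factor $\rho_\chi((q,2p))$, we may assume $(q,2p)=1$. Since $|qD|\le U$, we have $|I|+|I'|\le1/\delta$. So we can choose $j\in\{1,\dots,j_0\}$ outside $I\cup I'$.

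Pull $\chi$ back to $\mathrm{Pic}(4^\nu D)$. Distinct pairs remain distinct. By (a), (b) and multiplicativity,
$$\Big|\sum_qa_q\rho_\chi(q)\Big|\ll\frac{|\rho_\chi(p)-\rho_\chi(p^3)|}{|\mathcal L_j|}\,\Big|\sum_q\sum_{\ell\in\mathcal L_j}a_q\rho_\chi(q\ell^3)\Big|.$$
The integers $q\ell^3$ are distinct, prime to $p$, and at most $N=Q(2^{j+1}B)^3$. Moreover $p^4NT\ll Y_1P^{-2}$, so $p^4NT\le Y_1^{1-\delta/2}$. Proposition 3.1, applied with $Y_1$, bounds the total by
$$U^{O(\delta)}\,Y_1^{3/2}\,Q/B\ll U^{O(\delta)}\,Q\,Y_1^{7/6}Z^{1/3}.$$
Since $Y_1\ll Y+ZP^9$ and $\delta$ is arbitrary, the proposition follows. ∎

## 5. The sieve and its dual

Fix the sign $\pm$. Let $\sum'_F$ denote a sum over $\mathrm{GL}_2(\mathbb Z)$-orbits of integral binary cubic forms with $\pm\operatorname{Disc}F>0$, each weighted by $1/|\operatorname{Stab}F|$. These orbits correspond to cubic rings, with the same discriminants and automorphism groups. Put
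$$\xi^\pm(s,\Phi)=\sum\nolimits'_F\Phi(F)|\operatorname{Disc}F|^{-s}.$$
Let $\eta_p(F)$ be the number of zeros of $F$ in $\mathbb P^1(\mathbb F_p)$, and put $\lambda_p=\eta_p-1$. Extend both multiplicatively to squarefree indices. From now on $q$ is always squarefree.

We quote two results.

**(S1)** [BTT, Proposition 7.1]. Let $\Psi_{q^2}$ be the indicator function of the forms that are nonmaximal at every $p\mid q$. Then
$$\xi^\pm(s,\Psi_{q^2})=q^{-4s}\sum_{klm=q}\mu(l)k^{2s}\xi^\pm(s,\eta_{kl}).$$

**(S2)** [BTT, Theorem 2.4 and the remarks after it, applied to $\lambda_q$ by linearity]. The function $\xi^\pm(s,\lambda_q)$ is meromorphic, with polynomial growth in vertical strips. Its only poles are simple poles at $1$ and $5/6$, with residues
$$R_1(q)=\frac{\pi^2}{24}+\frac{\alpha^\pm}q,\qquad R_{5/6}(q)=\gamma^\pm q^{-1/3},$$
for constants $\alpha^\pm,\gamma^\pm$. The vector $\xi=(\xi^+,\xi^-)^t$ satisfies $\xi(1-s,\lambda_q)=q^{4s}M(s)\,\xi(s,\hat\lambda_q)$, where
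$$M(s)=\frac{3^{6s-2}}{2\pi^{4s}}\Gamma(s)^2\Gamma(s-\tfrac16)\Gamma(s+\tfrac16)\begin{pmatrix}\sin2\pi s&\sin\pi s\\3\sin\pi s&\sin2\pi s\end{pmatrix}.$$
The series $\xi(s,\hat\lambda_q)$ runs over the dual lattice $V^*$ of forms $F=ax^3+3bx^2y+3cxy^2+dy^3$ with $a,b,c,d\in\mathbb Z$. Its weight is
$$\hat\lambda_q(F)=q^{-4}\sum_{F'\bmod q}\lambda_q(F')\exp(2\pi i[F,F']/q),$$
where the pairing satisfies $[(vx-uy)^3,F']=\pm F'(u,v)$.

Multiply (S1) by $\mu(q)$ and sum over $q$. The local factor attached to a form is
$$1-p^{-2s}\eta_p+p^{-4s}\eta_p-p^{-4s}=(1-p^{-2s})(1-p^{-2s}\lambda_p).$$
So, summing over étale cubic $\mathbb Q$-algebras $K$,
$$\sum_{\pm D_K>0}\frac{|D_K|^{-s}}{|\operatorname{Aut}K|}=\frac1{\zeta(2s)}\sum_q\frac{\mu(q)}{q^{2s}}\,\xi^\pm(s,\lambda_q).\tag{5.1}$$

For $F\in V^*$ define the Hessian
$$H_F=(b^2-ac)x^2+(bc-ad)xy+(c^2-bd)y^2.$$
Then $\operatorname{Disc}F=-27\operatorname{disc}H_F$. We have
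$$\eta_p(F')=p^{-1}\sum_{(u:v)}\ \sum_{t\bmod p}\exp\big(2\pi i\,tF'(u,v)/p\big).$$
It follows that $\hat\lambda_p$ equals $1/p$ on the cone $\{t(v^3,-v^2u,vu^2,-u^3)\}$, origin included, and vanishes elsewhere. For every $p$ this cone is cut out by the coefficients of $H_F$. We recover Mori's formula (compare [BTT, Proposition 7.2]):
$$\hat\lambda_q(F)=q^{-1}\mathbf 1_{q\mid H_F}.\tag{5.2}$$

**Lemma 5.1.** *The weighted number of orbits of $F\in V^*$ such that $H_F$ is $n$ times a primitive form of discriminant $D\neq0$ equals*
$$\kappa_D\sum_{\chi\in\widehat{\mathrm{Pic}(D)},\ \chi^3=1}r_\chi(n).$$
*Here $\kappa_D=3/2$ if $D$ is a positive nonsquare, and $\kappa_D=1/2$ otherwise.*

*Proof.* We are counting rank two lattices with an integral symmetric trilinear form, each weighted by the reciprocal of its number of automorphisms. The determinant twist in the action used in [BTT] is removed by the automorphism $\gamma\mapsto(\det\gamma)\gamma$ of $\mathrm{GL}_2(\mathbb Z)$.

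The primitive form $H_F/n$ makes the lattice an invertible $\mathcal O_D$-module with $H_F(\alpha v)=\mathrm N(\alpha)H_F(v)$, in exactly two conjugate ways. Including this choice doubles the weighted count. We may then identify the lattice with an invertible fractional ideal $I$ in $k=\mathcal O_D\otimes\mathbb Q$.

In the coordinates $v,\bar v$, the Hessian is a nonzero multiple of $v\bar v$. The conditions $b^2=ac$, $c^2=bd$, $bc\ne ad$ force $b=c=0$. Hence
$$F(v)=\operatorname{Tr}\big(\omega v^3/\sqrt D\big)$$
for a unique $\omega\in k^\times$. The trace dual of $\mathcal O_D$ is $\mathcal O_D/\sqrt D$. So the trilinear form is integral exactly when $\mathfrak a=\omega I^3\subset\mathcal O_D$.

The change from a basis of $I$ to the coordinates $v,\bar v$ has squared determinant $D\,\mathrm N(I)^2$. Therefore
$$H_F(v)=\mathrm N(\omega)\mathrm N(I)^3\cdot\mathrm N(v)/\mathrm N(I),$$
which has content $\mathrm N(\mathfrak a)$.

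We must thus count pairs $(I,\omega)$ with $\mathfrak a$ integral of norm $n$, modulo $(I,\omega)\mapsto(tI,t^{-3}\omega)$ for $t\in k^\times$. Given $\mathfrak a$, there are $\sum_{\chi^3=1}\chi(\mathfrak a)$ classes $[I]$ with $[I]^3=[\mathfrak a]$. For each class, the choices of $\omega$ have total weight $|\mathcal O_D^\times/\mathcal O_D^{\times3}|/|\mathcal O_D^\times[3]|=2\kappa_D$. ∎

## 6. Estimating the dual sum

For $T\ge1$, a *$T$-weight* is a smooth function $w$ supported in $[1/4,2]$ with $\int|w^{(k)}|\ll_kT^{k-1}$ for all $k\ge1$. In vertical strips, integration by parts gives
$$\tilde w(\sigma+it)\ll_A(1+|t|)^{-1}(1+|t|/T)^{-A}.\tag{6.1}$$
Define
$$S(q;X,w)=\sum\nolimits'_F\lambda_q(F)\,w\big(q^2|\operatorname{Disc}F|/X\big),$$
$$E(q;X,w)=S(q;X,w)-\sum_{\sigma\in\{1,5/6\}}R_\sigma(q)\tilde w(\sigma)(X/q^2)^\sigma.$$

Apply Mellin inversion to $S$ and move the contour to $\Re s=-1$. Then use (S2), (5.2), and Lemma 5.1 with $n=eq$. This gives
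$$E(q;X,w)=\frac X{q^3}\sum_{e\ge1}\sum_D\kappa_D\sum_{\chi^3=1}r_\chi(eq)\,J\Big(\frac{Xe^2|D|}{q^4}\Big),\tag{6.2}$$
where
$$J(x)=\frac1{2\pi i}\int_{(2)}\tilde w(1-s)\,\mathcal M(s)\,x^{-s}\,ds.$$
Here $\mathcal M(s)$ is $27^{-s}$ times the entry of $M(s)$ determined by $\pm$ and the sign of $D$. It is holomorphic for $\Re s>1/6$ and **vanishes at $s=1$**. It satisfies $\mathcal M(\sigma+it)\ll(1+|t|)^{4\sigma-2}$.

**Lemma 6.1.** *For $x>0$, $j\ge0$ and $A\ge1$,*
$$\Big(x\frac d{dx}\Big)^jJ(x)\ll_jx^{-5/8}\,T^j\log2T,\qquad J(x)\ll_A(T^4/x)^A.$$
*If $T=1$, the first bound also holds with $x^{-1/2}$ in place of $x^{-5/8}$.*

*Proof.* The last two assertions follow from (6.1), on the lines $\Re s=A$ and $\Re s=1/2$.

For the first, take $\Re s=5/8$. The range $|t|\le1$ contributes $O(x^{-5/8})$. On a range $|t|\sim t_0\geq 1$, insert
$$\tilde w(1-s)=(s-1)^{-k}\int\Big(\Big(u\frac d{du}\Big)^kw\Big)(u)\,u^{-s}\,du.$$
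By Stirling's formula, for $t\ge1$,
$$s^j(s-1)^{-k}\mathcal M(s)=t^{j-k+1/2}\big(c\exp(4it\log t+ic't)+O(1/t)\big),$$
where $c\in\mathbb C$ (possibly zero) and $c'\in\mathbb R$ are constants. Negative $t$ are handled by conjugation.

After multiplication by $(xu)^{-it}$, the phase has second derivative $4/t$. The second derivative test bounds the contribution of the range by $O(x^{-5/8}t_0^{j-k+1}T^{k-1})$. Take $k=1$ for $t_0\le T$ and $k=j+2$ for $t_0>T$, and sum dyadically. ∎

**Proposition 6.2.** *Let $X\ge1$, $Q\ge1/2$ and $Z=QT\le X^2$. For any $T$-weight $w$ and any $|c_q|\le1$,*
$$\sum_{q\sim Q}c_qE(q;X,w)\ll X^\varepsilon\big(Z^2X^{-1/12}+X^{3/8}Z^{11/16}+X^{2/5}Z^{3/5}\big).$$

*Proof.* We split (6.2) into three parts, treating each sign of $D$ separately.

**Square $D$.** By Lemma 6.1 and (2.5), these contribute $O(X^{3/8+\varepsilon}Q^{1/2})$.

**Nonsquare $D$ and trivial $\chi$.** For each $q$ and $e$, the contribution is a constant times
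$$\frac X{q^3}\int_{(2)}\tilde w(1-s)\mathcal M(s)\Big(\frac{Xe^2}{q^4}\Big)^{-s}\mathcal R^{\operatorname{sgn}D}(s,eq)\,ds.\tag{6.3}$$
Since $\mathcal M(1)=0$, we can move to $\Re s=\sigma=3/5+\varepsilon$ without crossing a pole. Apply (6.1) and the first bound of Lemma 2.1. The sum over $e$ converges, because $2\sigma-(1-\sigma)/2>1$. The total is
$$\ll X^{1-\sigma+\varepsilon}Z^{4\sigma-2+(1-\sigma)/2}\ll X^{2/5+\varepsilon}Z^{3/5}.$$

**Nonsquare $D$ and $\chi$ of order $3$.** Split into dyadic ranges $|D|\sim Y$. By Lemma 6.1, these are negligible unless
$$e^2Y\le Z^4X^{-1+\varepsilon}.\tag{6.4}$$
Fix $e$ and $g=(q,e)$, and write $q=gq'$. Then $r_\chi(eq)=r_\chi(eg)\rho_\chi(q')$, and $|r_\chi(eg)|\le r_D(eg)$.

By Lemma 6.1, the function $u\mapsto J(Xe^2Yu/q^4)$ is $T$-smooth of size $X^\varepsilon(Xe^2Y/Q^4)^{-5/8}$. Apply Cauchy–Schwarz over the pairs $(D,\chi)$, followed by (2.4) and Proposition 4.2. The contribution of $e,g,Y$ is
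$$\ll X^\varepsilon\frac X{Q^3}\Big(\frac{Xe^2Y}{Q^4}\Big)^{-5/8}(YQ\mathcal B)^{1/2}=X^{3/8+\varepsilon}e^{-5/4}Y^{-1/8}\mathcal B^{1/2},\tag{6.5}$$
with $\mathcal B=Y^{7/6}Z^{1/3}+Z^{3/2}$.

Estimating the $q'$-sum trivially shows that $\mathcal B=YZ$ is also admissible. Since $\min(Z^{3/2},YZ)\le Y^{1/4}Z^{11/8}$, the contribution is
$$\ll X^{3/8+\varepsilon}e^{-5/4}\big(Y^{11/24}Z^{1/6}+Z^{11/16}\big).$$
Now insert (6.4), and sum over $Y$, over $g\mid e$ and over $e$. This gives $O\big(X^\varepsilon(Z^2X^{-1/12}+X^{3/8}Z^{11/16})\big)$. ∎

## 7. Proof of Theorem 1

Put
$$\mathcal N(X)=\sum_q\mu(q)\sum\nolimits'_{q^2|\operatorname{Disc}F|<X}\lambda_q(F),\qquad w_0=\mathbf 1_{[1/2,1)}.$$
Then $\mathcal N(X)-\mathcal N(X/2)=\sum_q\mu(q)S(q;X,w_0)$. Let $X$ be large and set $Z=X^{13/36}$. We shall prove
$$\sum_q\mu(q)E(q;X,w_0)\ll X^{23/36+\varepsilon}.\tag{7.1}$$

**Large $q$.** We have $|\lambda_q(F)|\le2^{\omega(q)}\gcd(q,\operatorname{content}F)$, where $\omega(q)$ counts the prime factors of $q$. There are $O(Y/c^4)$ orbits with $0<|\operatorname{Disc}F|\le Y$ and content divisible by $c$. Hence
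$$\sum_{q>Z}|E(q;X,w_0)|\ll X^{1+\varepsilon}/Z.$$

**Small $q$.** Consider $q\sim Q$, where $Q\le Z$ is a power of $2$, and put $T=Z/Q$. Choose $T$-weights $w,w_1$ with $|w-w_0|\le w_1$ and $\int w_1\ll1/T$. Proposition 6.2 gives
$$\sum_{q\sim Q}\mu(q)E(q;X,w)\ll X^\varepsilon\big(X^{23/36}+X^{359/576}+X^{37/60}\big)\ll X^{23/36+\varepsilon}.$$
Replacing $w$ by $w_0$ changes the polar terms by $O(X/(QT))=O(X/Z)$ in total.

To control the change in $S$, note that $\lambda_p\ge-1$. Therefore
$$|\lambda_q|\le\prod_{p\mid q}(\lambda_p+2)=\sum_{de=q}2^{\omega(e)}\lambda_d,$$
and so
$$\sum_{q\sim Q}|S(q;X,w-w_0)|\le\sum_{e<2Q}2^{\omega(e)}\sum_{d\sim Q/e}\mu^2(de)\,S(d;X/e^2,w_1).$$
The polar terms on the right total $O(X^{1+\varepsilon}/Z)$, since $\tilde w_1(\sigma)\ll1/T$. For the remainders, apply Proposition 6.2 with $X/e^2$, $Q/e$, $Z/e$ in place of $X$, $Q$, $Z$. Its three terms acquire the factors $e^{-11/6}$, $e^{-23/16}$ and $e^{-7/5}$. The sum over $e$ therefore converges, and is $O(X^{23/36+\varepsilon})$. This proves (7.1).

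**Conclusion.** The series $\sum_q\mu(q)R_\sigma(q)q^{-2\sigma}$ converge absolutely. Summing (7.1) over $X,X/2,X/4,\dots$ gives constants $b_1,b_2$ with
$$\mathcal N(X)=b_1X+b_2X^{5/6}+O(X^{23/36+\varepsilon}).$$
This also holds trivially for $0<X<1$.

By (5.1), the weighted number of étale cubic algebras with $0<\pm D_K<X$ is
$$\sum_{m\ge1}\mu(m)\mathcal N(X/m^2)=\frac{b_1}{\zeta(2)}X+\frac{b_2}{\zeta(5/3)}X^{5/6}+O(X^{23/36+\varepsilon}).$$
There are $3X/\pi^2+O(X^{1/2})$ quadratic fields of each sign in this range, and $O(X^{1/2})$ cyclic cubic fields. So the same weighted number equals
$$N_3^\pm(X)+\frac{3}{2\pi^2}X+O(X^{1/2}).$$
Thus $N_3^\pm(X)$ is a linear combination of $X$ and $X^{5/6}$, up to $O(X^{23/36+\varepsilon})$. By [BTT, Theorem 1.1], the coefficients must be $c_1^\pm$ and $c_2^\pm$. ∎

## 8. Proof of Theorem 2

We need a variant of Proposition 4.2 for long sums. It uses the familiar large sieve device of enlarging the conductor by an auxiliary prime.

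**Lemma 8.1.** *Let $1\le Y\le Q$ and $|a_q|\le1$. Summing over cubic fields $K$ and $K=\mathbb Q^3$,*
$$\sum_{|D_K|\le Y}\Big|\sum_{q\le Q}a_q\lambda_q(\mathcal O_K)\Big|\ll Q^{1+\varepsilon}Y^{3/4}.$$

*Proof.* The $O(Y^{1/2})$ algebras of square discriminant are handled trivially. For the others, we may assume that $|D_K|\sim Y$ and that $Q$ is large.

By Hasse [H], each noncyclic $K$ is determined by a character $\chi_K$ of order $3$ of $\mathrm{Pic}(D_K)$. Its conductor is that of the order $\mathcal O_{D_K}$, and $\zeta_K(s)/\zeta(s)=L(s,\chi_K)$. Hence $\lambda_q(\mathcal O_K)=\rho_{\chi_K}(q)$.

Put $L=Q^\varepsilon(Q/Y)^{1/2}$, and let $\mathcal L$ be the set of primes in $(L,2L]$. For $\ell\in\mathcal L$, let $\chi_{K,\ell}$ be the pullback of $\chi_K$ to $\mathrm{Pic}(\ell^2D_K)$. This order has no invertible ideal of norm $\ell$, so $\rho_{\chi_{K,\ell}}(q)=\mathbf 1_{\ell\nmid q}\lambda_q(\mathcal O_K)$.

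Let $m(q)\asymp|\mathcal L|$ be the number of $\ell\in\mathcal L$ not dividing $q$. Then
$$\sum_qa_q\lambda_q(\mathcal O_K)=\sum_{\ell\in\mathcal L}\sum_q\frac{a_q}{m(q)}\rho_{\chi_{K,\ell}}(q).$$
The pairs $(\ell^2D_K,\chi_{K,\ell})$ are distinct, and their discriminants have size $\asymp Q^{1+2\varepsilon}$. Cauchy–Schwarz and Proposition 4.2 with $T=1$ give
$$\sum_K\Big|\sum_qa_q\lambda_q(\mathcal O_K)\Big|^2\ll Q^{5/2+\varepsilon}/|\mathcal L|\ll Q^{2+\varepsilon}Y^{1/2}.$$
There are $O(Y)$ fields $K$, so another application of Cauchy–Schwarz finishes the proof. ∎

*Proof of Theorem 2.* By a partition of unity and rescaling, we may assume that $w$ is a $1$-weight. By (5.1), as in Section 7, it suffices to prove
$$\sum_q\mu(q)E(q;X,w)\ll X^{7/12+\varepsilon}.$$
The constants in the main terms are then fixed by Theorem 1.

For $q>2X^{1/2}$ we have $S(q;X,w)=0$, and these $q$ contribute $O(X^{1/2})$. It remains to treat dyadic ranges $q\sim Q\le2X^{1/2}$.

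**Case $Q\le X^{1/3}$.** Follow the proof of Proposition 6.2 with $T=1$.

- Square $D$ contribute $O(X^{13/24+\varepsilon})$.
- In (6.3), move to $\Re s=7/12$ and use the second bound of Lemma 2.1. The sum over $e$ converges, since $7/6-5/32>1$. The total is $\ll X^{5/12+\varepsilon}Q^{1/3+5/32}\ll X^{7/12+\varepsilon}$.
- In (6.5), use the exponent $1/2$ from Lemma 6.1 in place of $5/8$. By (6.4) we have $Y\le QX^\varepsilon$, so $\mathcal B\ll Q^{3/2}X^\varepsilon$. The total is $\ll X^{1/2+\varepsilon}Q^{1/4}\ll X^{7/12+\varepsilon}$.

**Case $Q>X^{1/3}$.** Here we estimate $S$ directly. The polar terms involving $\alpha^\pm$ and $\gamma^\pm$ contribute $O(X^{1/2})$.

First consider reducible forms of nonsquare discriminant. Each has a unique rational root, and so is equivalent to some $y(bx^2+cxy+dy^2)$. Its discriminant is $b^2D$, where $D=c^2-4bd$. The stabilizer of the root contains the unipotent group with index $4$, and that group acts by $c\mapsto c+2b$.

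For such a form, $\lambda_q$ counts the $x$ modulo $q$ with $q\mid bx^2+cx+d$. This condition is equivalent to $(c+2bx)^2\equiv D\pmod{4bq}$. So these forms contribute
$$\frac12\sum_{b\ge1}b^{-2s}\mathcal A^\pm(s,bq)$$
to $\xi^\pm(s,\lambda_q)$.

Apply Mellin inversion and Lemma 2.1, and move to $\Re s=7/12$. The residue at $1$ is $\zeta(2)/4=\pi^2/24$, which accounts exactly for the remaining polar term. The error is
$$\ll\sum_{q\sim Q}(X/q^2)^{7/12}q^{5/32+\varepsilon}\ll X^{7/12}.$$

Every other form corresponds to an order $R$, of some index $e$, in a cubic field $K$ or in $K=\mathbb Q^3$. By [DW], the orders of $K$ are counted according to index by
$$\zeta_K(s)\zeta(2s)\zeta(3s-1)/\zeta_K(2s).$$
So there are at most $\nu(e)$ of index $e$, where $\sum\nu(e)e^{-s}=\zeta(s)^3\zeta(2s)\zeta(3s-1)$.

With $g=(q,e)$, we have $\lambda_q(R)=\lambda_g(R)\lambda_{q/g}(\mathcal O_K)$ and $|\lambda_g(R)|\le g$. Only $|D_K|\le2X/(Qe)^2$ occur, and this bound is at most $2Q/g$. Separate the variables in $w$ by Mellin inversion, and apply Lemma 8.1. The contribution is
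$$\ll X^\varepsilon\sum_e\nu(e)\sum_{g\mid e}g\cdot\frac Qg\Big(\frac X{Q^2e^2}\Big)^{3/4}\ll X^{3/4+\varepsilon}Q^{-1/2}\ll X^{7/12+\varepsilon}.\qquad∎$$
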